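\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bn}{\mathbb{N}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\ini}{\mathrm{in}_{\prec}}
\newcommand{\pos}{\mathrm{pos}}
\def\demo{\noindent{\bf Proof. }}
\def\fin{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\begin{document}

\begin{center}
{\bf STANLEY--REISNER IDEALS AND THE GR\"OBNER BASES\\ OF NORMAL TORIC IDEALS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Sturmfels conjectured that the toric ideal of a normal lattice polytope has a Gr\"obner basis of degree at most the Krull dimension $d$ of its toric ring, and he asked whether it has a Cohen--Macaulay initial ideal. Ho\c sten and Thomas asked whether it has an initial ideal without embedded primes. We answer the three questions in the negative. For every constant $C$ we construct a normal polytope such that, for every term order, the initial ideal has an embedded prime and a minimal generator of degree greater than $Cd$. This generator is forced by one member of a fixed list of faces. Normality is achieved, without changing these faces, by adjoining vectors attached to the minimal generators of a Stanley--Reisner ideal.
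\end{abstract}

\section{Introduction}

Gr\"obner bases of toric ideals link commutative algebra with triangulations of polytopes and with test sets in integer programming, see \cite{St1}. The toric ideals that behave best are those of normal configurations, and a basic problem is to decide how much of this good behaviour can be kept in an initial ideal. This article shows that the two main properties, the degree bound and the Cohen--Macaulay property, can be lost for all term orders at once.

Let $K$ be a field and let $A=\{{\bf a}_1,\dots,{\bf a}_m\}$ be a configuration that generates a lattice $\Lambda$ of rank $d$. The {\em toric ideal} $I_A\subset K[x_1,\dots,x_m]$ is the kernel of the homomorphism $x_i\mapsto {\bf t}^{{\bf a}_i}$, and the quotient ring has Krull dimension $d$. We write $\pos(A)$ for the rational cone spanned by $A$. The configuration is {\em graded} if some homomorphism $\Lambda\to\bz$ takes the value $1$ on every ${\bf a}_i$. It is {\em normal} if $\bn A=\Lambda\cap\pos(A)$. A graded normal configuration is the set of lattice points of a normal polytope of dimension $d-1$.

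If $A$ is normal, then $K[x_1,\dots,x_m]/I_A$ is Cohen--Macaulay \cite{Ho}. If $A$ is also graded, then $I_A$ is generated in degree at most $d$ \cite[Theorem 13.14]{St1}. These two facts led to the following questions about a graded normal configuration.
\begin{enumerate}
\item[(Q1)] Does $I_A$ have a Gr\"obner basis whose elements have degree at most $d$?
\item[(Q2)] Does $I_A$ have a Cohen--Macaulay monomial initial ideal?
\item[(Q3)] Does $I_A$ have a monomial initial ideal without embedded primes?
\end{enumerate}
A positive answer to (Q1) was conjectured by Sturmfels \cite{St2}, and (Q2) is also due to him, see \cite{OT}. Question (Q3) is the algebraic form of the problem of Ho\c sten and Thomas \cite{HT}, whether every normal matrix admits a generic cost vector for which all the integer programs are solved by Gomory's group relaxations. The last two questions were asked for all normal configurations, graded or not.

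The answers are positive when $A$ is $\Delta$-normal, that is, when it has a regular triangulation such that the vectors of $A$ in each cell generate all lattice points of the corresponding cone. This was proved in \cite{HT} for (Q3) and by O'Shea and Thomas \cite{OT} for (Q1) and (Q2). In the other direction, there are normal polytopes with no regular unimodular triangulation \cite{OH}, with no unimodular cover \cite{BG}, and there are normal configurations that are not $\Delta$-normal \cite{OT}. To the best of our knowledge the three questions have remained open.

Our main result, Theorem 5.3, answers all of them. {\em For every $C>0$ there is a graded normal configuration $A$ such that every monomial initial ideal of $I_A$ has an embedded prime and a minimal generator of degree greater than $Cd$.} Thus no linear function of $d$ can replace the bound in (Q1).

The starting point is an idea of Katsabekis, Morales and Thoma \cite{KMT}. They showed that the faces of $\pos(A)$, together with its minimal non-faces, single out monomials that must occur in every system of equations of the toric variety. They start from a given cone. Here we first prescribe a list of faces that force the monomials we want, and afterwards we build a normal configuration around them. The minimal generators of the Stanley--Reisner ideal of this list tell us where new vectors have to be placed. We also use three known devices: restriction to faces \cite{OHH}, Lawrence pairs of variables \cite[Chapter 7]{St1}, and the replacement of a variable by a product of variables, which is a special case of the bouquets of \cite{PTV}. The use of a linear dependence among relations to defeat every term order goes back to Ohsugi and Hibi \cite{OH}.

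Section 2 collects the facts about toric ideals that we need. In section 3 we show how to complete a configuration to a normal one while keeping a given list of normal faces. In section 4 we introduce faces called traps and prove Theorem 4.3, which turns a sufficiently rich list of traps into a counterexample. In section 5 we write down such lists explicitly.

\section{Basics on toric ideals}

It is convenient to describe a configuration by its relations. Let $V$ be a finite set of variables. We write $[x]\in\bz^V$ for the unit vector of $x\in V$, and $u(x)$ for the entry of a vector $u$ at $x$. Let $L\subset\bz^V$ be a {\em saturated} lattice, which means that $\Lambda=\bz^V/L$ is free. The classes ${\bf a}_x\in\Lambda$ of the vectors $[x]$ form a configuration $A$, and
$$I_A=({\bf x}^{u_+}-{\bf x}^{u_-}\mid u\in L)\subset K[V].$$
Every configuration arises in this way. At intermediate stages we allow different variables to have the same vector. In these terms $A$ is normal if and only if, for every $v\in\bz^V$,
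\begin{equation}\label{normal}
(v+\bq L)\cap\bq^V_{\ge0}\neq\emptyset\quad\Longrightarrow\quad (v+L)\cap\bn^V\ne\emptyset .
\end{equation}

A term order $\prec$ on $K[V]$ makes $\bz^V$ a totally ordered group, with $u\succ0$ if and only if ${\bf x}^{u_+}\succ{\bf x}^{u_-}$. For $v\in\bn^V$ we have
\begin{equation}\label{standard}
{\bf x}^v\in\ini(I_A)\quad\Longleftrightarrow\quad v+u\ge0\ \hbox{ for some }u\in L\hbox{ with }u\prec0 .
\end{equation}
Every minimal generator of $\ini(I_A)$ is the leading monomial of an element of every Gr\"obner basis for $\prec$.

A {\em grading} is a homomorphism $\Lambda\to\bz$. It is the same thing as an integer function on $V$ that is orthogonal to $L$. If a grading $\omega$ is nonnegative on $A$, the vectors of $A$ on which it vanishes span a face of $\pos(A)$.

\begin{lemma}
Let $\omega$ be a grading that is nonnegative on $A$, and let $F=\{x\in V\mid \omega({\bf a}_x)=0\}$. If $v\in\bn^V$ is supported in $F$, $u\in L$ and $v+u\ge0$, then $u$ is supported in $F$.
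\end{lemma}
\demo The sum $\sum_x(v+u)(x)\,\omega({\bf a}_x)$ is zero and its terms are nonnegative. Hence $v+u$ is supported in $F$, and so is $u$. \fin

\begin{theorem}{\rm\cite[Theorem 8.3 and Corollary 8.4]{St1}}
Let $A$ be graded. The minimal primes of $\ini(I_A)$ are the ideals $(x\mid x\notin\sigma)$, where $\sigma$ runs over the maximal simplices of a regular triangulation of $A$. In particular, for each such $\sigma$ the vectors ${\bf a}_x$, $x\in\sigma$, form a basis of $\Lambda\otimes\bq$.
\end{theorem}

Let $\delta$ be a grading with $\delta({\bf a}_x)\ge2$ for all $x\in V$. We replace each variable $x$ by the product of $\delta({\bf a}_x)$ new variables. More precisely, we set
$$\widetilde V=\{x_{(j)}\mid x\in V,\ 1\le j\le\delta({\bf a}_x)\}$$
and define $\iota:\bz^V\to\bz^{\widetilde V}$ by $\iota(u)(x_{(j)})=u(x)$. The image of $\iota$ is a direct summand, so the lattice $\iota(L)$ is saturated. We denote its configuration by $A^\delta$.

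\begin{lemma}
i) The configuration $A^\delta$ is graded, its vectors are distinct, and each of them is a vertex of their convex hull. Its rank is $\mathrm{rank}\,\Lambda+\sum_{x\in V}(\delta({\bf a}_x)-1)$.\\
ii) If $A$ is normal, then $A^\delta$ is normal.\\
iii) A term order $\prec$ on $K[\widetilde V]$ induces through $\iota$ a term order on $K[V]$. For these orders, ${\bf x}^{\iota(v)}\in\ini(I_{A^\delta})$ if and only if ${\bf x}^v\in\ini(I_A)$. The minimal generators of $\ini(I_{A^\delta})$ are the monomials ${\bf x}^{\iota(v)}$, where ${\bf x}^v$ is a minimal generator of $\ini(I_A)$.
\end{lemma}
\demo i) For $u\in L$ the sum of the entries of $\iota(u)$ is $\sum_x\delta({\bf a}_x)u(x)=0$, so $A^\delta$ is graded. For $j\neq j'$, the function with value $1$ at $x_{(j)}$, value $-1$ at $x_{(j')}$ and value $0$ elsewhere is a grading. Its maximum is attained only at $x_{(j)}$. The rank is $|\widetilde V|-\mathrm{rank}\,L$.

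For $w\in\bz^{\widetilde V}$ define $\underline w\in\bz^V$ by $\underline w(x)=\min_j w(x_{(j)})$. For every $u\in\bq L$,
$$w+\iota(u)\ge0\quad\Longleftrightarrow\quad \underline w+u\ge0 .$$
Together with (\ref{normal}) this gives ii). Together with (\ref{standard}) it shows that ${\bf x}^w\in\ini(I_{A^\delta})$ if and only if ${\bf x}^{\underline w}\in\ini(I_A)$. Now iii) follows, because $w\ge\iota(\underline w)$, and $\iota(v)\le\iota(v')$ is equivalent to $v\le v'$. \fin

The lemma turns any normal configuration with a positive grading into a normal polytope. A variable of large weight then contributes a large amount to the degree, but also to the dimension. For this reason we shall give large weight to only a few variables, and we must be able to achieve normality without creating more of them.

\section{Stanley--Reisner ideals and normality}

In this section and in the next one, $A$ is a graded configuration with set of variables $V$ and lattice of relations $L$. We denote by $\deg$ the grading that is equal to $1$ on $A$.

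\begin{definition}
Two variables $x^+,x^-$ form a {\em pair} if $u(x^+)=-u(x^-)$ for all $u\in L$. Equivalently, the function that is $1$ on these two variables and $0$ on all others is a grading.
\end{definition}

We fix $n$ disjoint pairs $s_i^+,s_i^-$, $1\le i\le n$, and denote their gradings by $\gamma_1,\dots,\gamma_n$. These $2n$ variables are called {\em heavy} and all the others {\em light}.

\begin{theorem}
Let $\omega_1,\dots,\omega_h$, $h\geq 1$, be gradings that take values in $\{0,1\}$ on $A$ and vanish on the heavy variables. Put $A_j=\{{\bf a}\in A\mid\omega_j({\bf a})=0\}$ and suppose that $\Lambda\cap\pos(A_j)=\bn A_j$ for all $j$. Then there is a finite set $B\subset\Lambda$ such that $A\cup B$ is normal and, for every ${\bf b}\in B$,
$$\deg({\bf b})>0,\qquad \gamma_i({\bf b})=0\ \hbox{ for all } i,\qquad \omega_j({\bf b})>0\ \hbox{ for all } j.$$
\end{theorem}
\demo Let $\Gamma$ be the simplicial complex on the light variables whose faces are the sets on which some $\omega_j$ vanishes. Let $\mathcal N$ be the set of its minimal non-faces, that is, of the supports of the minimal generators of its Stanley--Reisner ideal. For $\nu\in\mathcal N$ put ${\bf b}_\nu=\sum_{x\in\nu}{\bf a}_x$. Then
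$$\deg({\bf b}_\nu)>0,\qquad\gamma_i({\bf b}_\nu)=0,\qquad 1\le\omega_j({\bf b}_\nu)\le|V|$$
for all $i$ and $j$. Put $\tau_i={\bf a}_{s_i^+}-{\bf a}_{s_i^-}$. The gradings $\deg$, $\gamma_1,\dots,\gamma_n$ and $\omega_1,\dots,\omega_h$ all vanish on $\tau_i$.

Let $k=2|V|$ and let $\sigma$ be the rational cone spanned by $A$ and by all the vectors
$${\bf b}_\nu+k(\pm\tau_1\pm\cdots\pm\tau_n),\qquad\nu\in\mathcal N .$$
A cube is the convex hull of its vertices. So the elements of $\sigma$ are exactly the vectors that have an expression
\begin{equation}\label{expr}
{\bf w}=\sum_{x\in V}c_x{\bf a}_x+\sum_{\nu\in\mathcal N}\mu_\nu{\bf b}_\nu+\sum_{i=1}^n\theta_i\tau_i
\end{equation}
with rational coefficients, where $c_x\ge0$, $\mu_\nu\ge0$ and $|\theta_i|\le k\mu$ for $\mu=\sum_\nu\mu_\nu$. In particular the gradings $\gamma_i$ and $\omega_j$ are nonnegative on $\sigma$, and $\deg$ is positive on $\sigma\setminus\{0\}$. Let ${\bf w}\in\Lambda\cap\sigma$. The rest of the proof has four steps.

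\medskip\noindent{\bf Step 1.} {\em If $\omega_j({\bf w})=0$ for some $j$, then ${\bf w}\in\bn A$.}
In (\ref{expr}) all the $\mu_\nu$ must vanish, hence so do all the $\theta_i$. Moreover $c_x=0$ whenever ${\bf a}_x\notin A_j$. Therefore ${\bf w}\in\Lambda\cap\pos(A_j)=\bn A_j$.

\medskip\noindent{\bf Step 2.} {\em If $\omega_j({\bf w})>0$ for all $j$, then ${\bf w}$ has an expression (\ref{expr}) with $k\mu\ge1$.}
Start from any expression, and let $S$ be the set of light variables with $c_x\ge1/k$. Suppose first that $S$ contains a minimal non-face $\nu$. We subtract $1/k$ from $c_x$ for each $x\in\nu$ and add $1/k$ to $\mu_\nu$. This is again an expression (\ref{expr}) of ${\bf w}$, and it has $k\mu\ge1$. Otherwise $S$ is a face of $\Gamma$, so some $\omega_j$ vanishes on $S$. Since $\omega_j({\bf w})$ is a positive integer,
$$1\le\omega_j({\bf w})\le\frac{|V|}{k}+|V|\mu=\frac12+\frac{k\mu}{2},$$
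and the original expression already has $k\mu\ge1$.

\medskip\noindent{\bf Step 3.} {\em If $\omega_j({\bf w})>0$ for all $j$ and $\gamma_i({\bf w})>0$, then ${\bf w}-{\bf a}_{s_i^+}$ or ${\bf w}-{\bf a}_{s_i^-}$ belongs to $\sigma$.}
Take an expression with $k\mu\ge1$, and let $c^+,c^-$ be the coefficients of ${\bf a}_{s_i^+},{\bf a}_{s_i^-}$ in it. Then $c^++c^-=\gamma_i({\bf w})\ge1$. Interchanging $s_i^+$ and $s_i^-$ if necessary, we may assume that $\theta_i\ge0$. Put $\varepsilon=\min\{c^-,1\}$ and use the identity
$$\varepsilon\,{\bf a}_{s_i^-}=\varepsilon\,{\bf a}_{s_i^+}-\varepsilon\,\tau_i$$
to replace $(c^+,c^-,\theta_i)$ by $(c^++\varepsilon,\,c^--\varepsilon,\,\theta_i-\varepsilon)$. We have $-k\mu\le-1\le\theta_i-\varepsilon\le k\mu$, so the result is still an expression (\ref{expr}). In it the coefficient of ${\bf a}_{s_i^+}$ is at least $1$, which proves the claim.

\medskip\noindent{\bf Step 4.} By Gordan's lemma the semigroup $\{{\bf w}\in\Lambda\cap\sigma\mid\gamma_i({\bf w})=0\hbox{ for all }i\}$ is generated by finitely many nonzero vectors. Let $B$ consist of those generators on which all the $\omega_j$ are positive. The remaining generators lie in $\bn A$ by Step 1, so this semigroup is contained in $\bn(A\cup B)$. Steps 1 and 3 and induction on $\sum_i\gamma_i({\bf w})$ now show that every ${\bf w}\in\Lambda\cap\sigma$ lies in $\bn(A\cup B)$. As $A\cup B\subset\sigma$, the configuration $A\cup B$ is normal. \fin

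The theorem gives no control over the size of $B$. What matters is that $B$ contains no new heavy vector and no vector of the prescribed faces.

\section{Initial ideals of a normal toric ideal}

We keep the notation of section 3 and fix an integer $M\ge2$.

\begin{definition}
An {\em $M$-trap} is a triple $(E,e,f)$, where $E$ is a union of disjoint pairs of light variables and $e,f\in L$ vanish on $E$, such that the following hold.\\
i) Every $u\in\bq L$ whose entries on $E$ are integers belongs to $L+\bq e+\bq f$.\\
ii) Every $u\in L$ that vanishes on $E$ belongs to $\bz e+\bz f$.\\
iii) For every $x\in V$, the vector $(e(x),f(x))$ is one of
$$(0,0),\quad(\pm1,0),\quad(0,\pm1),\quad(1,1),\quad(1,-M).$$
The value $(1,-M)$ is taken at some variable $z$, and the value $(-1,0)$ is taken at some heavy variable $s$.\\
A term order $\prec$ on $K[V]$ is {\em caught} by the trap if $e\succ0$ and $(M-1)e+f\prec0$.
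\end{definition}

Informally, the move $e$ increases the cost and produces one copy of $z$. The move $f$ gains more than has been spent, but it needs $M$ copies of $z$.

The indicator function of $E$ is a grading $\omega_E$, since $E$ is a union of disjoint pairs. It vanishes on the heavy variables. We put $A_E=\{{\bf a}_x\mid x\notin E\}$, so that $\pos(A_E)$ is a face of $\pos(A)$.

\begin{lemma}
If $(E,e,f)$ is an $M$-trap, then $\Lambda\cap\pos(A_E)=\bn A_E$.
\end{lemma}
\demo An element of $\Lambda\cap\pos(A_E)$ is represented by some $v\in\bz^V$, and also by some $v'\in\bq_{\ge0}^V$ that vanishes on $E$. The difference $v-v'\in\bq L$ has integer entries on $E$. By condition i), after changing $v$ by an element of $L$, we have $v'=v+\xi e+\eta f$ with $\xi,\eta\in\bq$. In particular $v$ vanishes on $E$. It is enough to show that
$$v''=v+\lceil\xi\rceil e+\lfloor\eta\rfloor f\ge0 .$$
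Condition iii) gives $v''(x)>v'(x)-1$ for every $x$. Indeed, the difference $v''(x)-v'(x)$ is nonnegative for the values $(0,0)$, $(1,0)$, $(0,-1)$ and $(1,-M)$. For each of the values $(-1,0)$, $(0,1)$ and $(1,1)$ it contains exactly one term that can be negative, and that term is greater than $-1$. Since $v''(x)$ is an integer and $v'(x)\ge0$, we get $v''(x)\ge0$. \fin

\begin{theorem}
Suppose that $A$ has finitely many $M$-traps such that every term order on $K[V]$ is caught by one of them. Then there is a constant $c>0$ with the following property. For every integer $\lambda\ge0$ there is a graded normal configuration $\widetilde A$ of rank $d=c+2n\lambda$ such that, for every term order $\prec$,\\
i) the ideal $\ini(I_{\widetilde A})$ has a minimal generator of degree at least $(M-1)(\lambda+2)$,\\
ii) the ideal $\ini(I_{\widetilde A})$ has an embedded prime.\\
The vectors of $\widetilde A$ are distinct, and all of them are vertices of their convex hull.
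\end{theorem}
\demo We first construct $\widetilde A$, then we exhibit a monomial forced by a trap, and finally we deduce i) and ii).

\medskip\noindent{\bf Step 1.} By Lemma 4.2, Theorem 3.2 applies to the gradings $\omega_E$ of the traps. Let $A'=A\cup B$ be the resulting normal configuration. Its set of variables is $V'=V\sqcup B$, and we denote its lattice of relations by $L'$. The elements of $L'$ supported in $V$ are those of $L$. Since the $\gamma_i$ vanish on $B$, the heavy variables still form pairs for $L'$.

Put $\delta=2\deg+\lambda(\gamma_1+\cdots+\gamma_n)$. This grading is at least $2$ on $A'$, and it equals $\lambda+2$ on the heavy variables. Let $\widetilde A=(A')^\delta$. By Lemma 2.3 it is graded and normal, its vectors are distinct vertices, and its rank is $c+2n\lambda$, where
$$c=\mathrm{rank}\,\Lambda+\sum_{x\in V'}(2\deg({\bf a}_x)-1).$$

\medskip\noindent{\bf Step 2.} Fix a term order $\prec$ on the polynomial ring of $\widetilde A$. It induces term orders on $K[V']$ and on $K[V]$. The latter is caught by a trap $(E,e,f)$. Thus $e\succ0$ and $(M-1)e+f\prec0$, and in particular $f\prec0$.

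Let $z$ and $s$ be as in condition iii), and let $\bar s$ be the partner of $s$. Then $(e(\bar s),f(\bar s))=(1,0)$. Define $m\in\bn^{V'}$ by
$$m(s)=M-2,\qquad m(\bar s)=0,\qquad m(z)=1,$$
by $m(x)=M$ for all other $x\in V\setminus E$, and by $m(x)=0$ for $x\in E\cup B$. We claim that
\begin{equation}\label{forced}
{\bf x}^m\notin\ini(I_{A'}),\qquad s\,{\bf x}^m\in\ini(I_{A'}),\qquad \bar s\,{\bf x}^m\in\ini(I_{A'}).
\end{equation}

Let $u\in L'$ satisfy $m+u\ge0$. The grading $\omega_E$ is zero on $V\setminus E$ and positive on $E\cup B$. By Lemma 2.1 the vector $u$ is supported in $V\setminus E$. By condition ii) we have $u=\xi e+\eta f$ with $\xi,\eta\in\bz$. The entries of $m+u$ at $\bar s$, $s$ and $z$ give
$$\xi\ge0,\qquad \xi\le M-2,\qquad 1+\xi-M\eta\ge0 .$$
Hence $M\eta\le M-1$, so $\eta\le0$. From $\xi\ge0$, $\eta\le0$, $e\succ0$ and $f\prec0$ we obtain $u\succeq0$. By (\ref{standard}) this proves the first assertion.

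The vector $(M-1)e+f\prec0$ has entries $-(M-1)$, $M-1$ and $-1$ at $s$, $\bar s$ and $z$. Its other entries are at least $-M$, and it is supported in $V\setminus E$. So $m+[s]+(M-1)e+f\ge0$, which proves the second assertion. In the same way $-e\prec0$ and $m+[\bar s]-e\ge0$, which proves the third.

\medskip\noindent{\bf Step 3.} By (\ref{forced}), some minimal generator of $\ini(I_{A'})$ divides $s\,{\bf x}^m$ but not ${\bf x}^m$. Its exponent at $s$ is $M-1$. By Lemma 2.3 iii) it gives a minimal generator of $J=\ini(I_{\widetilde A})$ of degree at least $(M-1)\,\delta({\bf a}_s)=(M-1)(\lambda+2)$. This proves i).

By (\ref{forced}) and Lemma 2.3 iii), the monomial ideal $J:{\bf x}^{\iota(m)}$ is proper and contains the two products $\prod_js_{(j)}$ and $\prod_j\bar s_{(j)}$. Let $P$ be a minimal prime of this ideal. Then $P$ is an associated prime of $J$, and it contains some $s_{(j)}$ and some $\bar s_{(j')}$. Since $s,\bar s$ form a pair for $L'$, the variables $s_{(j)},\bar s_{(j')}$ form a pair for $\iota(L')$. The grading of this pair is nonzero and vanishes on all the variables outside $P$. Hence the vectors of these variables do not span a space of dimension $d$. By Theorem 2.2, $P$ is not a minimal prime of $J$. This proves ii). \fin

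\section{No linear bound holds}

In this section we construct, for every $r\ge3$, a configuration with $n=2r$ heavy pairs that satisfies the hypothesis of Theorem 4.3 with $M=2^{r-1}-1$. Put $T=2^{r-1}$, so that $T$ is even and $M=T-1\ge3$.

Let $\mathcal A_1$ be a set of $2^r$ indices $\alpha$, in bijection $\alpha\mapsto S_\alpha$ with the subsets of $\{1,\dots,r\}$. Let $\mathcal A_2$ be a disjoint set of $2^r$ indices, in bijection $\alpha\mapsto S_\alpha$ with the subsets of $\{r+1,\dots,2r\}$. We call $\mathcal A_1$ and $\mathcal A_2$ the two {\em blocks}. Let $Q$ be the set of quadruples $q=(\alpha,\beta,\alpha',\beta')$ such that $\alpha\ne\beta$ lie in one block and $\alpha'\ne\beta'$ lie in the other. The set $V$ consists of the variables
$$s_i^\pm,\qquad y_{\alpha,0}^\pm,\qquad y_{\alpha,1}^\pm,\qquad p_{q,t}^\pm,\qquad z_{\alpha,t},$$
where $1\le i\le2r$, $\alpha\in\mathcal A_1\cup\mathcal A_2$, $q\in Q$ and $t\in\bz/T\bz$. The heavy variables are the $s_i^\pm$. We abbreviate $\langle x\rangle=[x^+]-[x^-]$ and $Z_\alpha=\sum_t[z_{\alpha,t}]$, and we define
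$$g_\alpha^0=\langle y_{\alpha,0}\rangle+\sum_{i\in S_\alpha}\langle s_i\rangle+Z_\alpha,\qquad g_\alpha^1=\langle y_{\alpha,1}\rangle,\qquad g_\alpha=g_\alpha^0+g_\alpha^1 .$$
For $q=(\alpha,\beta,\alpha',\beta')\in Q$ and $t\in\bz/T\bz$, with parity $\varepsilon\in\{0,1\}$, put
\begin{align*}
e_q&=g_\alpha-g_\beta,\\
f_{q,t}&=(g^\varepsilon_{\alpha'}-g^\varepsilon_{\beta'})+(Z_\alpha-T[z_{\alpha,t}])+(\langle p_{q,t+1}\rangle-\langle p_{q,t}\rangle).
\end{align*}
When we sum over $t$ the last two brackets cancel, and each parity occurs $T/2$ times. Therefore
\begin{equation}\label{sum}
\sum_{t}f_{q,t}=\frac T2\,(g_{\alpha'}-g_{\beta'}).
\end{equation}

Let $L$ be the set of integer vectors in the rational span of all the $e_q$ and $f_{q,t}$, and let $A_{(r)}$ be the configuration of this saturated lattice. The entries of each $e_q$ and of each $f_{q,t}$ add up to zero, so $A_{(r)}$ is graded. Any two variables denoted $x^+,x^-$ form a pair. Finally, let $E_{q,t}$ be the set of all variables of the form $y^\pm$ or $p^\pm$ at which both $e_q$ and $f_{q,t}$ vanish. It is a union of disjoint pairs of light variables.

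\begin{proposition}
Every triple $(E_{q,t},e_q,f_{q,t})$ is an $M$-trap.
\end{proposition}
\demo Write $q=(\alpha,\beta,\alpha',\beta')$, $E=E_{q,t}$, $e=e_q$ and $f=f_{q,t}$, and let $\varepsilon$ be the parity of $t$.

We begin with condition iii). The two blocks involve different variables, so the supports of $e$ and $f$ meet only in the variables $z_{\alpha,t'}$. There the vector $(e(x),f(x))$ is $(1,1-T)=(1,-M)$ for $t'=t$, and it is $(1,1)$ for $t'\ne t$. All the other entries of $e$ and $f$ are $0$ or $\pm1$. Since $S_\alpha\neq S_\beta$, there is an index $i$ in their symmetric difference, and one of $s_i^+,s_i^-$ has the value $(-1,0)$.

Now let $u\in\bq L$ have integer entries on $E$. We can write
$$u=\sum_\kappa c_\kappa g_\kappa+\sum_{q',t'}d_{q',t'}f_{q',t'},$$
where the rational numbers $c_\kappa$ add up to zero on each block. By (\ref{sum}) we may add a constant to all the $d_{q',t'}$ with a fixed $q'$, at the cost of changing the $c_\kappa$ but not their sums on the blocks. So we may assume that $d_{q',t+1}=0$ for every $q'\in Q$.

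The entry of $u$ at $p^+_{q',t'}$ is $d_{q',t'-1}-d_{q',t'}$. This variable belongs to $E$ unless $q'=q$ and $t'\in\{t,t+1\}$. Going through $t'=t+2,t+3,\dots$ we find that $d_{q',t'}$ is an integer for every $(q',t')\ne(q,t)$. Since $f$ vanishes on $E$, it follows that $\sum_\kappa c_\kappa g_\kappa$ has integer entries on $E$.

For $\kappa\notin\{\alpha,\beta\}$ the variable $y^+_{\kappa,1-\varepsilon}$ belongs to $E$, and the entry of this sum there is $c_\kappa$. So these $c_\kappa$ are integers. Then $c_\alpha+c_\beta$ is an integer too, because the sums on the blocks are zero. Hence
$$u-c_\alpha e-d_{q,t}f=(c_\alpha+c_\beta)g_\beta+\sum_{\kappa\ne\alpha,\beta}c_\kappa g_\kappa+\sum_{(q',t')\ne(q,t)}d_{q',t'}f_{q',t'}$$
is an integer vector of $\bq L$, that is, an element of $L$. This proves condition i).

If $u$ vanishes on $E$, the same argument shows that all the coefficients on the right hand side are zero. So $u=c_\alpha e+d_{q,t}f$. Here $c_\alpha=u(y^+_{\alpha,0})$ and $d_{q,t}=u(p^+_{q,t+1})$, and both are integers when $u\in L$. This proves condition ii). \fin

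\begin{proposition}
Every term order on $K[V]$ is caught by one of the traps $(E_{q,t},e_q,f_{q,t})$.
\end{proposition}
\demo The vectors $g_\kappa$ are distinct. Consider all the differences $g_\alpha-g_\beta\succ0$ with $\alpha,\beta$ in a common block, and choose the smallest one, $e=g_\alpha-g_\beta$. In the other block choose $\alpha'$ with $g_{\alpha'}$ smallest and $\beta'$ with $g_{\beta'}$ largest. Put $q=(\alpha,\beta,\alpha',\beta')$, so that $e=e_q$.

The other block has $2T$ elements. If we list its vectors $g_\kappa$ in increasing order, each of the $2T-1$ consecutive differences is at least $e$. Hence
$$g_{\alpha'}-g_{\beta'}\preceq-(2T-1)e .$$
Let $f$ be the smallest of the $T$ vectors $f_{q,t}$. By (\ref{sum}) we have $Tf\preceq\frac T2(g_{\alpha'}-g_{\beta'})$, and therefore $2f\preceq-(2T-1)e$. As $M-1=T-2$, we conclude that
$$2\big((M-1)e+f\big)\preceq(2T-4)e-(2T-1)e=-3e\prec0 .$$
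Thus $e\succ0$ and $(M-1)e+f\prec0$. \fin

\begin{theorem}
For every $C>0$ there is a normal lattice polytope whose configuration of lattice points $A$, of rank $d$, has the following properties over every field and for every term order $\prec$.\\
i) Every Gr\"obner basis of $I_A$ for $\prec$ contains an element of degree greater than $Cd$.\\
ii) The ideal $\ini(I_A)$ has an embedded prime. In particular it is not Cohen--Macaulay.\\
Moreover, the only lattice points of the polytope are its vertices. Consequently (Q1), (Q2) and (Q3) have negative answers.
\end{theorem}
\demo Choose $r\ge3$ with $(2^{r-1}-2)/(4r)>C$. By Propositions 5.1 and 5.2, Theorem 4.3 applies to $A_{(r)}$ with $n=2r$ and $M=2^{r-1}-1$. For every $\lambda$ it gives a graded normal configuration of rank $d=c+4r\lambda$, where $c$ does not depend on $\lambda$. Each of its initial ideals has an embedded prime and a minimal generator of degree at least $(2^{r-1}-2)(\lambda+2)$. For large $\lambda$ this degree exceeds $Cd$. A Cohen--Macaulay ideal has no embedded primes. The last assertion about the polytope holds because a graded normal configuration contains all the lattice points of its convex hull. \fin

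\begin{remark}{\rm
For (Q2) and (Q3) it is enough to take $r=3$ and $\lambda=0$. For (Q1) it is enough to take $r=6$ and $\lambda$ large, since $(2^5-2)/24=5/4$. For $r=10$ and $\lambda$ large we obtain an ideal that is generated in degree at most $d$, while each of its Gr\"obner bases needs degree greater than $12d$.}
\end{remark}

\begin{remark}{\rm
In the language of \cite{HT}, Theorem 5.3 ii) says that the normal matrix with columns $A$ has no generic cost vector that defines a Gomory family. For every generic cost vector, some feasible integer program with this matrix is solved by none of the group relaxations indexed by the maximal cells of the regular triangulation.}
\end{remark}

\begin{remark}{\rm
The construction is effective, but the polytopes have very large dimension, because the set $B$ of Theorem 3.2 comes from a Hilbert basis. We have not determined the smallest dimension of a counterexample. We also do not know whether the least degree of a Gr\"obner basis of a normal polytope is bounded by a polynomial in $d$, or by any function of $d$. The faces used here are singular, so our results leave open the conjectures on quadratic equations and quadratic Gr\"obner bases of smooth projective toric varieties.}
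\end{remark}

\end{document}
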